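\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{definition}[theorem]{\it Definition}
\numberwithin{equation}{section}
\def\E{\mathbb E}\def\P{\mathbb P}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\w{\omega}\def\e{\varepsilon}\def\cE{\mathcal E}\def\cA{\mathcal A}\def\cB{\mathcal B}
\def\riU{\mathrm{ri}\,\mathcal U}\def\sF{\mathsf F}\def\sC{\mathsf C}
\newcommand{\site}[1]{\langle#1\rangle}

\begin{document}
\title[Rates for Busemann functions]{Rates of convergence to Busemann functions\\ in the corner growth model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider planar directed last-passage percolation with general i.i.d.\ weights that are bounded below and have $p>2$ moments. In almost every direction, increments of passage times to a point at distance $n$ are within $n^{-\theta+o(1)}$ of the Busemann function in $L^1$, where $\theta=\min\{\frac13,\frac{p-2}{2p-1}\}$. No regularity of the weight distribution or the limit shape is assumed. The exponent is attained by exponential weights and, in directions of curvature, by power tails of index $p\le5$. For $p>4$ we also obtain a polynomial rate, and a H\"older continuous gradient of the limit shape, in every direction outside the percolation cone.
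\end{abstract}
\maketitle

\section{Introduction}

In the corner growth model each site of $\Z^2$ carries an independent copy $\w_x$ of a random weight. The last-passage time from $x$ to $y\ge x$ is
\[G_{x,y}=\max\sum_{k=0}^{n-1}\w_{x_k},\]
maximized over paths $x=x_0,\dots,x_n=y$ with steps $e_1$ and $e_2$. Its growth rate in direction $\xi$ is the shape function $g(\xi)$. The {\sl Busemann function} in that direction is the limit of $G_{x,u}-G_{y,u}$ as $u$ recedes along $\xi$. These limits are the stationary states of the model and generate its infinite geodesics. Our subject is the speed at which they are reached.

Georgiou, Rassoul-Agha and Sepp\"al\"ainen \cite{GRS} constructed stationary cocycles for weights that are bounded below and have $p>2$ moments. Their Theorem 2.2 identifies a cocycle as the Busemann limit when $g$ is differentiable at $\xi$ and at the ends of the linear segment through $\xi$. Janjigian, Rassoul-Agha and Sepp\"al\"ainen proved strong existence and uniqueness of the cocycles \cite{JRS1}. Adapting \cite{OAI}, they then proved that $g$ is differentiable when $p>4$ \cite{JRS2}. These theorems give no rate. Rates are known for exponential weights, where the cocycles are explicit \cite{BBS,BF,EJS}.

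We prove a rate under exactly the weight assumptions of \cite{GRS}. From five moments on, its exponent is the Kardar--Parisi--Zhang value $1/3$. Below five moments it agrees with the scaling predicted for heavy tails in \cite{Zha,BBP}. The regime of tail index below $2$, where $g$ is infinite, was treated in \cite{HM}.

The proof is an induction over scales for truncated weights. At each scale we delete a strip of sites along a competition interface, which shows that transversal increments grow at most diffusively. The van den Berg--Kesten inequality converts this into concentration of passage times. A lattice animal bound then lets us raise the truncation level, and path crossing recovers transversal control for the new weights. Possible corners and flat pieces of $g$ are handled by skipping the scales at which they interfere.

Several of these steps have relatives. Editing the lattice along a competition interface recalls the coupling of Ferrari and Pimentel \cite{FP}. For uniform weights, Qian \cite{Qia} proves diffusive estimates for Busemann increments and an $n^{1/4}$ lower bound on fluctuations, by arguments that include insertion and disjoint occurrence and are credited there to earlier drafts. We claim no priority for diffusive bounds with light tails. The perturbation in a tube in Lemma \ref{lm:tube} is a classical idea \cite{NP}, and change of measure and disjoint occurrence both appear in \cite{JRS2}.

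\smallskip
{\bf Organization of the paper.} Section \ref{s:main} states the results and what they leave open. Section \ref{s:dual} introduces tilts and reduces the rate to a bound on expectations. Section \ref{s:one} proves the estimates for one scale, and Section \ref{s:ind} iterates them. The upper bounds are completed in Section \ref{s:up} and the lower bounds are in Section \ref{s:low}. Appendix \ref{app} collects standard inequalities.

\smallskip
{\bf Notation and conventions.} Directions are points of $\riU=\{(v,1-v):0<v<1\}$, and $\bar g(v)=g(v,1-v)$. Positive constants $c$ and $C$ may change from line to line.

\section{Main results}\label{s:main}

\subsection{Assumptions}
Throughout the paper
\begin{equation}\label{ass}
\begin{gathered}
\text{the weights are i.i.d., nonconstant and bounded below,}\\
\text{and $\E|\w_0|^p<\infty$ for a given $p>2$.}
\end{gathered}
\end{equation}
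Then $g(\xi)=\lim n^{-1}G_{0,\lfloor n\xi\rfloor}$ is finite, continuous and concave. Call $\xi=(v,1-v)$ {\sl curved} if $\bar g'(v)$ exists and $cs^2\le\bar g(v)+s\bar g'(v)-\bar g(v+s)\le Cs^2$ for small $|s|$.

\subsection{Cocycles}
By \cite[Theorem 4.2]{GRS}, an extension of the probability space carries for each $\xi\in\riU$ an integrable field $B=B^\xi$, denoted $B^{\xi+}$ there, with these properties. The pair $(\w,B)$ is stationary under lattice shifts, and
\begin{equation}\label{coc}
B(x,y)+B(y,z)=B(x,z),\qquad \w_x=B(x,x+e_1)\wedge B(x,x+e_2).
\end{equation}
The vector $(\E B(0,e_1),\E B(0,e_2))$ is a one-sided gradient of $g$ at $\xi$. For each $z$, the weights $\{\w_x:x\le z\}$ are independent of $\{\w_x,B(x,x+e_1),B(x,x+e_2):x\not\le z\}$. Applied one site at a time, this shows that the increments of $B$ along an antidiagonal are independent of all weights strictly below it.

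\subsection{Busemann functions}
The error in the Busemann limit at endpoint $u$ is
\[\cE^\xi(u)=\sum_{i=1}^2\E\bigl|G_{0,u}-G_{e_i,u}-B^\xi(0,e_i)\bigr|.\]
Set
\[\theta=\min\Bigl\{\frac13,\frac{p-2}{2p-1}\Bigr\},\qquad \chi=1-2\theta=\max\Bigl\{\frac13,\frac3{2p-1}\Bigr\}.\]

\begin{theorem}\label{th:ae}
The following holds for Lebesgue-almost every $\xi\in\riU$, including every curved direction and every interior point of a linear segment of $g$. For each $\e>0$ and all large $n$,
\[\cE^\xi(u)\le n^{-\theta+\e}\qquad\text{whenever $u\in\Z_+^2$, $|u|_1=n$ and $|u-n\xi|_1\le n^{1-\theta}$.}\]
\end{theorem}

For integer weights it follows that the increments {\sl equal} the Busemann function outside an event of probability $n^{-\theta+\e}$.

With more than four moments we can reach the exceptional directions, with a smaller exponent. For $\xi=(v,1-v)$ write $u_n=(\lfloor nv\rfloor,n-\lfloor nv\rfloor)$.

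\begin{theorem}\label{th:all}
Let $p>4$ and $\theta_0=\min\{\frac14,\frac{p-4}{p+2}\}$. Let $\mathcal K\subset\riU$ be a compact segment on which $g<\operatorname{ess\,sup}\w_0$.
\begin{enumerate}
\item[(i)] For each $\e>0$ and all large $n$, $\ \sup_{\xi\in\mathcal K}\cE^\xi(u_n)\le n^{-\theta_0+\e}$.
\item[(ii)] On $\mathcal K$ the gradient $\nabla g$ exists and is H\"older continuous of every order below $\min\{\frac12,\frac{p-4}4\}$.
\end{enumerate}
\end{theorem}

The equality $g=\operatorname{ess\,sup}\w_0$ occurs only on the percolation cone of a maximal atom \cite[Theorem 2.10]{GRS}. Theorem \ref{th:ae} covers the interior of that cone. So for $p>4$ at most two directions are left without a polynomial rate.

\subsection{Fluctuations and sharpness}
The proof also gives the upper bound predicted in \cite{Zha,BBP}, over the whole range $p>2$.

\begin{theorem}\label{th:fl}
If $\xi$ is curved, then $\E|G_{0,u_n}-g(u_n)|\le n^{\chi+o(1)}$.
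\end{theorem}

\begin{theorem}\label{th:low}
{\rm(i)} For exponential weights and every $\xi\in\riU$, $\ \cE^\xi(u_n)\ge cn^{-1/3}$ for large $n$.

{\rm(ii)} Suppose $cx^{-\alpha}\le\P(\w_0>x)\le Cx^{-\alpha}$ for large $x$, where $2<\alpha\le5$. In every curved direction, $\cE^\xi(u_n)=n^{-(\alpha-2)/(2\alpha-1)+o(1)}$.
\end{theorem}

The natural conjecture is that the exponent $\theta$ is valid in every direction. We do not prove this, and for $p\le4$ we get no rate on the exceptional null set. Nor do we prove that curved directions exist for heavy tails, so sharpness below five moments is conditional on that. Theorems \ref{th:ae} and \ref{th:all} need no curvature.

\section{Convex duality}\label{s:dual}

\subsection{Tilts}
By adding a constant we assume $\w_x\ge0$. Write $\site{t,x}$ for the site $(x,t-x)$, with {\sl time} $t$ and {\sl position} $x$. Each step of a path raises the position by $0$ or $1$. The {\sl $\beta$-value} of a path is its weight plus $\beta$ times its displacement. Let $H^\beta_{s,t}(x)$ be the largest $\beta$-value of a path from $\site{s,x}$ to time $t$. Abbreviate $H^\beta_t(x)=H^\beta_{0,t}(x)$ and $H^\beta_t=H^\beta_t(0)$. By \cite[Section 2.2]{GRS},
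\[\lambda(\beta):=\lim_{t\to\infty}t^{-1}H_t^\beta=\max_{0\le w\le1}\{\bar g(w)+\beta w\}.\]
A maximizing $w$, that is, a subgradient of $\lambda$ at $\beta$, is {\sl dual} to $\beta$. The slope of $\bar g$ is infinite at $0$ and $1$ \cite[Lemma 3.1]{GRS}. Hence $\lambda''$ is a probability measure whose support is unbounded on both sides. Define
\[\Gamma(\beta,d)=\lambda(\beta+d)+\lambda(\beta-d)-2\lambda(\beta)=\int(d-|s-\beta|)^+\lambda''(ds).\]
This is at most $d$ and increases with the interval $[\beta-d,\beta+d]$. For $w$ dual to $\beta$,
\begin{equation}\label{sub}
\lambda(\beta\pm d)\le\lambda(\beta)\pm wd+\Gamma(\beta,d).
\end{equation}
The same objects for the weights $\w_x\wedge K$ are written $G^K$, $H^{K,\beta}$, $\lambda_K$ and $\Gamma_K$.

Two paths that change order must meet, and can then exchange tails. So $G_{\site{0,x+1},\site{t,y}}-G_{\site{0,x},\site{t,y}}$ is nondecreasing in $y$. We use the standard consequence that maximizing over one endpoint preserves order of increments:
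\begin{equation}\label{mono}
\begin{gathered}
\text{if $f_1-f_2$ is nondecreasing, then so is $\hat f_1-\hat f_2$,}\\
\text{where }\hat f(x)=\max_y\{G_{\site{0,x},\site{t,y}}+f(y)\}.
\end{gathered}
\end{equation}
The same holds with the roles of $x$ and $y$ exchanged.

\subsection{Regular directions}
Given $\xi=(v,1-v)$, put $\beta_*=\E B(0,e_2)-\E B(0,e_1)$. Then $v$ is dual to $\beta_*$ and $\lambda(\beta_*)=\E B(0,e_2)$. Define
\begin{gather*}
\Phi(s)=\lambda(\beta_*+s)-\lambda(\beta_*)-vs,\qquad m(d)=\lambda''[\beta_*-d,\beta_*+d],\\
V_+(d)=\lambda'_+(\beta_*+d)-v,\qquad V_-(d)=v-\lambda'_-(\beta_*-d).
\end{gather*}
Thus $\Phi$ is convex, $0\le\Phi(s)\le|s|$, and $m=V_++V_-$. Call $\xi$ {\sl regular} if $m(1)>0$ and, for some $c>0$,
\begin{equation}\label{reg}
\frac{V_\pm(d)}d\ge\frac c{\log^3(2/d)}\cdot\frac{m(D)}D\qquad\text{for all }0<d\le D\le1.
\end{equation}

\begin{lemma}\label{lm:reg}
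Almost every direction is regular. So are curved directions and interior points of linear segments.
\end{lemma}

\begin{proof}
In a curved direction $\Phi(s)\asymp s^2$ and $V_\pm(d)\asymp d$. Inside a linear segment $V_\pm\ge c$. This proves the second claim.

Let $d=2^{-k}$ and $D=2^{-l}$ with $0\le l\le k$. For each interval $U=[id,(i+1)d)$, discard those $v$ that lie within $(k+1)^{-3}(d/D)\lambda''(U+[-D,D])$ of $\lambda'_-(id)$ or $\lambda'_-((i+1)d)$. The total length discarded is at most $C(k+1)^{-3}$, which is summable over $l$ and $k$. If $\beta_*\in U$, then $v$ lies between these two points, and $V_\pm(d)$ is at least the distance to the nearer one. By Borel--Cantelli, almost every $v$ satisfies \eqref{reg} for dyadic $d,D$ with $d$ small. Only countably many $v$ have $m(1)=0$. Monotonicity extends \eqref{reg} to all $d\le D$ with a smaller $c$.
\end{proof}

\subsection{Reduction to expectations}
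Fix $n$, write $G(x,y)=G_{\site{0,x},\site{n,y}}$, and for $x<y\le x+n$ set
\[\Delta(x,y)=B(\site{0,x},\site{0,x+1})-G(x,y)+G(x+1,y).\]
The two increments $G_{0,u}-G_{e_i,u}$ equal $\w_0+(G_{e_2,u}-G_{e_1,u})^\pm$, and by \eqref{coc} those of $B$ equal $\w_0+B(e_2,e_1)^\pm$. Therefore
\begin{equation}\label{ED}
\cE^\xi(\site{n+1,y})=\E|\Delta(0,y)|.
\end{equation}

\begin{lemma}\label{lm:soft}
Let $y,W\ge1$ be integers with $y+W\le n$. Then
\[W\,\E\Delta(0,y)^+\le n\lambda(\beta_*)-\E\max_{z\ge y+W}\{G(0,z)+\beta_*z\}.\]
If $W\le y\le n$, the same holds for $\Delta(0,y)^-$ with the maximum over $z\le y-W$.
\end{lemma}

\begin{proof}
By \eqref{coc}, $Q(x,z)=B(\site{0,x},\site{n,z})-G(x,z)$ is nonnegative. It vanishes at the endpoint $z=Y(x)$ of the path that follows minimal increments of $B$ and takes $e_1$ in a tie. Such paths merge when they meet, so $Y$ is nondecreasing.

Now $\Delta(x,z)=Q(x,z)-Q(x+1,z)$ is nondecreasing in $z$. Extend it by $-\infty$ for $z\le x$ and $+\infty$ for $z>x+n$. Then $\Delta(x,Y(x))\le0\le\Delta(x,Y(x+1))$. So $\Delta(x,z)>0$ forces $z>Y(x)$, and hence $\Delta(x',z)\ge0$ for all $x'<x$.

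Let $X$ be the smallest maximizer in the statement. Telescoping up to the last positive term gives
\[\sum_{x=0}^{W-1}\Delta(x,y+x)^+\le\sum_{x=0}^{W-1}\Delta(x,X)^+\le Q(0,X).\]
The terms on the left are equal in distribution. Since $X$ is independent of the increments of $B$ at time $n$, we have $\E B(0,\site{n,X})=n\lambda(\beta_*)-\beta_*\E X$. This proves the first claim. For the second, sum over $-W\le x\le-1$.
\end{proof}

\section{Estimates at a single scale}\label{s:one}

From here on $L\to\infty$ is a real parameter. All other quantities may depend on $L$, with two restrictions. Tilts stay bounded. Times, positions, truncation levels, the positive parameters $R,D,\delta,\delta',\eta$ and their reciprocals are bounded by some fixed power of $L$. Truncation levels are at least $1$, and inequalities are asserted for large $L$.

An event holds {\sl with overwhelming probability} (w.o.p.)\ if it fails with probability smaller than every power of $L^{-1}$. Statements are made for all admissible parameters, so they are uniform over polynomial ranges. Thus we may intersect polynomially many translates of such events. We may also take expectations of w.o.p.\ inequalities between polynomially bounded variables, with negligible error.

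\begin{definition}
Property $\sF_K(\delta,R)$ holds at $\beta$ if for all $t$ and $x$, w.o.p.,
\[|H_t^{K,\beta}(x)-H_t^{K,\beta}(0)|\le R+\delta|x|.\]
\end{definition}

\subsection{Deletion along a competition interface}
The first lemma lowers the slope in $\sF$ while almost preserving the product of the two parameters.

\begin{lemma}\label{lm:del}
Let $\delta\le D\le R$, $K\le R$ and $\delta'\le\delta^2/D$. If $\sF_K(D,R)$ holds at $\beta$ and $\beta\pm\delta$, then $\sF_K(\delta',LRD/\delta')$ holds at $\beta$.
\end{lemma}

\begin{proof}
All weights are truncated at $K$, and value means $\beta$-value. Fix $t$, write $H=H_t^{K,\beta}$, and set
\[Z(x)=\max_y\{H(y)-\delta|y-x|\},\qquad S_x=Z(x)-Z(0),\qquad \ell=\lceil R/D\rceil.\]
The process $Z$ is stationary and $\delta$-Lipschitz, so $\E S_x=0$ and $|S_x|\le\delta|x|$.

{\bf Step 1.} Fix $x\ge0$ and $c\in\R$ with $|c|\le\delta(x+\ell)$. Define initial profiles $a^0_0(y)=-\delta|y|$ and $a_0^1(y)=-\delta|y-x-\ell|-c$. Let $a_k^i(y)$ be the maximum, over paths from time $0$ to $\site{k,y}$, of the value plus $a^i_0$ at the starting point. Then $\max a_t^0=Z(0)$ and $\max a^1_t=Z(x+\ell)-c$.

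By \eqref{mono} the increments of $a^i_k$ lie between those produced by the initial profiles $\pm\delta y$. At time $k$ these profiles have become
\[\pm\delta y+\max_z\{G^K_{\site{0,z},\site{k,y}}+(\beta\mp\delta)(y-z)\}.\]
Counting the weight at time $k$ instead of time $0$ changes the maximum by at most $K$. By reflection it then has the law of the process $H_k^{K,\beta\mp\delta}(-y)$. Hence w.o.p.
\begin{equation}\label{inc}
|a_k^i(y+\ell)-a^i_k(y)|\le2K+R+(D+\delta)\ell\le7R.
\end{equation}

{\bf Step 2.} By \eqref{mono}, $a_k^1-a_k^0$ is nondecreasing. So there is $\varphi_k\in\Z\cup\{\pm\infty\}$ such that $a^0_k(y)\ge a_k^1(y)$ exactly when $y<\varphi_k$. Call these sites {\sl blue}. An optimal path for $a^0$ that ends at a blue site is entirely blue, because a strict advantage of $a^1$ would be carried along it. Delete $\ell$ sites at the interface:
\[\w'_{\site{k,y}}=\begin{cases}\w_{\site{k,y}},&y<\varphi_k,\\ \w_{\site{k,y+\ell}},&y\ge\varphi_k.\end{cases}\]
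Since $\varphi_k$ depends only on weights at times before $k$, the array $\w'$ is i.i.d.\ with the original law. Let $Z'$ be computed from $\w'$, and put
\[M=Z(0)\vee(Z(x+\ell)-c),\qquad M'=Z'(0)\vee(Z'(x)-c).\]
We claim that \eqref{inc} implies
\begin{equation}\label{MM}
M-M'\le14R\cdot\mathbf 1\{0<S_{x+\ell}-c\le14R\}.
\end{equation}
If $S_{x+\ell}\le c$, an optimal path for $Z(0)$ is blue, and $M'\ge M$. Otherwise let $\gamma$ be optimal for $Z(x+\ell)$. If $\gamma_k-\ell\ge\varphi_k$ for all $k<t$, then $\gamma-\ell$ collects the same weights in $\w'$, and again $M'\ge M$.

In the remaining case let $k<t$ be the last time at which $\site{k,\gamma_k-\ell}$ is blue. Then
\[a_k^0(\gamma_k-\ell)\ge a_k^1(\gamma_k-\ell)\ge a^1_k(\gamma_k)-7R.\]
In $\w'$, follow the blue optimal path to this site and continue along $\gamma-\ell$. This gives $M'\ge M-7R-K$. Furthermore $a^0_k(\gamma_k)\ge a_k^1(\gamma_k)-14R$, so continuing along $\gamma$ in $\w$ gives $Z(0)\ge M-14R$. This proves \eqref{MM}.

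{\bf Step 3.} Taking expectations in \eqref{MM}, up to a negligible error
\[\E(S_{x+\ell}-c)^+-\E(S_x-c)^+\le14R\,\P(0<S_{x+\ell}-c\le14R).\]
The left side vanishes for $|c|>\delta(x+\ell)$. For fixed $q>2$, integrate against $q(q-1)|c|^{q-2}dc$ and use $\E S_x=\E S_{x+\ell}$:
\[\E|S_{x+\ell}|^q\le\E|S_x|^q+C_qR^2\,\E(|S_{x+\ell}|+R)^{q-2}.\]
So $\sigma=\max_{j\le N}\|S_{j\ell}\|_q$ satisfies $\sigma^q\le C_qNR^2(\sigma+R)^{q-2}$, and hence $\sigma\le C_qR\sqrt N$. As $q$ is arbitrary, w.o.p.
\begin{equation}\label{Zd}
|Z(x)-Z(y)|\le L^{1/4}\bigl(R+\sqrt{RD|x-y|}\,\bigr)\le2L^{1/2}RD/\delta'+\delta'|x-y|.
\end{equation}

{\bf Step 4.} If $y$ attains $Z(x)$, then $Z(y)-Z(x)\ge\delta|x-y|$. The first bound in \eqref{Zd} gives $|x-y|\le4L^{1/2}RD/\delta^2$. By $\sF_K(D,R)$ at $\beta$,
\[0\le Z(x)-H(x)\le R+D|x-y|\le5L^{1/2}RD/\delta'.\]
Combine this with \eqref{Zd}.
\end{proof}

\subsection{Concentration}

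\begin{lemma}\label{lm:bk}
Let $\delta\le1\le R$. If $\sF_K(\delta,R)$ holds within $9\delta$ of $\beta$, then w.o.p.
\[|H_t^{K,\beta}-t\lambda_K(\beta)|\le C\Lambda,\qquad\Lambda=R+t\Gamma_K(\beta,9\delta),\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Omit $K$ from $H$. Let $W=\lceil3R/\delta\rceil$, and for $|i|\le3$ put
\[\beta_i=\beta+3i\delta,\qquad Y_i=H_t^{\beta_i}(iW)-t\lambda_K(\beta_i).\]
If optimal paths for $Y_i$ and $Y_{i+1}$ meet, exchanging their tails gives, with $x=iW$,
\[3\delta W\le H_t^{\beta_i}(x+W)-H_t^{\beta_i}(x)+H_t^{\beta_{i+1}}(x)-H_t^{\beta_{i+1}}(x+W).\]
W.o.p.\ the right side is at most $2R+2\delta W<3\delta W$. So w.o.p.\ the seven optimal paths are disjoint. Moving their starting points to $0$ costs at most $CR$, and $H_t^\beta$ is convex in $\beta$. Hence w.o.p.
\begin{equation}\label{cvx}
2Y_i\le Y_{i-1}+Y_{i+1}+C\Lambda\qquad\text{for }|i|\le2.
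\end{equation}

For the upper tail, take $\cA=\{2Y_i>1+C\Lambda\}$ and $\cB=\{Y_{i-1}+Y_{i+1}>1\}$. Outside a negligible event, $\cA$ implies that $\cA$ and $\cB$ occur disjointly. By \eqref{BK}, $\P(\cA)(1-\P(\cB))$ is negligible. The $Y_j$ are polynomially bounded and have mean at most $0$ by \eqref{az}, so $1-\P(\cB)$ is at least a fixed power of $L^{-1}$. Thus $Y_i\le C\Lambda$ w.o.p.\ for $|i|\le2$.

For the lower tail, let $w$ be a subgradient of $\lambda_K$ at $\beta$, and let $T\ge t$. Split paths at time $t$ and apply $\sF_K$ to $H^\beta_{t,T}$. With \eqref{sub} this gives w.o.p.
\begin{align*}
H_T^\beta-H^\beta_{t,T}(\lfloor tw\rfloor)&\le2R+\max_\pm\{H_t^{\beta\pm3\delta}\mp3\delta tw\}\\
&\le t\lambda_K(\beta)+Y_1\vee Y_{-1}+C\Lambda.
\end{align*}
Take expectations and average over $T=t,2t,\dots,Nt$. The left side becomes $N^{-1}\E H^\beta_{Nt}$. By \eqref{az} this exceeds $t\lambda_K(\beta)-1$ when $N$ is a high power of $L$. So $\E(Y_1\vee Y_{-1})\ge-C\Lambda$.

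It follows that for one sign, say $+$, the event $\cB=\{Y_1\ge-C\Lambda-1\}$ has probability at least a fixed power of $L^{-1}$. By \eqref{cvx} at $i=1$ and the upper bound on $Y_2$, outside a negligible event $\cB$ implies that $\cB$ and $\cA=\{Y_0\ge-C'\Lambda\}$ occur disjointly. By \eqref{BK}, $\P(\cB)(1-\P(\cA))$ is negligible. So $\cA$ holds w.o.p.
\end{proof}

Next we admit larger weights and express the error through the untruncated $\lambda$.

\begin{proposition}\label{pr:big}
There is a constant $C_0$, depending only on the weight distribution, with this property. Let $\delta\le1$, $L/\delta\le K\le R$ and $\eta=RK^{1-p}/\delta$. If $\sF_K(\delta,R)$ holds within $C_0\delta$ of $\beta$, then for $K'\ge K$, w.o.p.,
\[|H_t^{K',\beta}-t\lambda(\beta)|\le L(R+K')+C_0t\bigl(\Gamma(\beta,C_0\delta)+\eta\bigr).\]
\end{proposition}

\begin{proof}
{\bf Step 1.} Let $w$ be a subgradient of $\lambda_K$ at $\beta$, and abbreviate $\Gamma_K=\Gamma_K(\beta,10\delta)$. Use Lemma \ref{lm:bk} at $\beta\pm\delta$, together with \eqref{sub}. W.o.p., every path segment of duration $s$ and displacement $X$ has $K$-truncated $\beta$-value at most
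\begin{equation}\label{seg}
s\lambda_K(\beta)+C_1(R+s\Gamma_K)-\delta|X-ws|.
\end{equation}
Let $W=R/\delta$ and $\tau=aR/\eta$, where $a\in(0,1)$ is a constant chosen below. Both are at least $1$. Group the sites $\site{k,x}$ into blocks according to $(\lfloor k/\tau\rfloor,\lfloor(x-wk)/W\rfloor)$. A block has at most $4\tau W=4aRK^{p-1}$ sites, and $\E(\w_0-K)^+\le CK^{1-p}$. By Rosenthal's inequality, the sum of $(\w_x-K)^+$ over a block has $L^p$ norm at most
\[C\bigl(aR+(aRK^{p-1})^{1/p}\bigr)\le Ca^{1/p}R.\]
By \eqref{animal} and \eqref{self}, w.o.p.\ the sum of $(\w_x\wedge K'-K)^+$ over any connected set of $k$ blocks containing the origin is at most $Ca^{1/p}Rk+LK'$.

Cut a path from the origin to time $t$ into pieces. End a piece as soon as its duration reaches $\tau$ or $|X-ws|$ reaches $(C_1+1)W$. If there are $N$ pieces, the path lies in a connected set of at most $C_2N$ blocks, with $C_2$ independent of $a$. Choose $a$ so small that the excess weight of the path is at most $RN+LK'$. On a piece of the second kind, $C_1R-\delta|X-ws|\le-R$. There are at most $t/\tau+1$ other pieces. Summing \eqref{seg}, w.o.p.
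\begin{equation}\label{up}
H_t^{K',\beta}\le t\lambda_K(\beta)+C(R+t\Gamma_K+t\eta)+LK'.
\end{equation}

{\bf Step 2.} Let $f=\lambda-\lambda_K\ge0$. In \eqref{up} take expectations, with $K'$ and then $t$ equal to high powers of $L$. By \eqref{az} and \eqref{trunc}, $f(\beta)\le C_3(\Gamma_K+\eta)$. Use this at the tilts $\beta+10i\delta$ for $|i|<J$, where $J$ is a constant with $C_3(\pi/2J)^2\le\frac12$. With $f_i=f(\beta+10i\delta)$ and $e=\Gamma(\beta,10J\delta)+\eta$ it yields
\[f_i\le C_3(e+2f_i-f_{i-1}-f_{i+1}).\]
Multiply by $\psi_i=\cos(\pi i/2J)$ and sum by parts over $|i|<J$. The boundary terms are nonpositive, and $2\psi_i-\psi_{i-1}-\psi_{i+1}\le(\pi/2J)^2\psi_i$. So $\sum\psi_if_i\le2JC_3e+\frac12\sum\psi_if_i$. Hence $f(\beta)\le Ce$, and $\Gamma_K\le\Gamma(\beta,10\delta)+2f(\beta)\le Ce$. The upper bound now follows from \eqref{up}. The lower bound follows from $H^{K'}\ge H^K$ and Lemma \ref{lm:bk}.
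\end{proof}

\begin{definition}
Property $\sC_K(\delta,R,\eta)$ holds at $\beta$ if for all $t$, w.o.p.,
\[|H_t^{K,\beta}-t\lambda(\beta)|\le R+C_0t\bigl(\Gamma(\beta,C_0\delta)+\eta\bigr).\]
\end{definition}

\subsection{From concentration back to increments}
Let $K\le R$. Call $[\alpha-d,\alpha+d]$ a {\sl $(K,R)$-barrier} if for $\beta\in\{\alpha,\alpha\pm d\}$ and all $t$, w.o.p.,
\[|H_t^{K,\beta}-t\lambda(\beta)|\le R+te,\qquad\text{where } e=\Gamma(\alpha,d)/(11L).\]

\begin{lemma}\label{lm:bar}
{\rm(a)} Suppose that for every fixed $J$ and all large $L$, each of $[\beta-D,\beta]$ and $[\beta,\beta+D]$ contains $J$ disjoint $(K,R)$-barriers. Then $\sF_K(D,4R)$ holds at $\beta$.

{\rm(b)} Suppose $\sC_K(\delta,R,\eta)$ holds within $L^4\delta\le1$ of $\alpha$, and $\Gamma(\alpha,L^3\delta)\ge L^2\eta$. Then $\alpha$ is the center of a $(K,R)$-barrier of length $O(L^3\delta)$.
\end{lemma}

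\begin{proof}
Part (a). Omit $K$ and let $\nabla_t^\beta(x)=H_t^\beta(x+1)-H_t^\beta(x)+\beta$. By \eqref{mono} this is nondecreasing in $\beta$. Consider a barrier and a time $t$. If $te<R$, then w.o.p.\ $H_t^{\alpha-d}(\cdot)$ oscillates by at most $4R$. If $te\ge R$, we claim that with $s=\lceil t/L\rceil$, w.o.p.
\begin{equation}\label{jump}
\nabla_t^{\alpha-d}(x)\le\nabla_s^{\alpha+d}(x).
\end{equation}
Indeed, all errors up to time $t$ are then at most $2te$. Let $X$ be the displacement at time $s$ of an optimal path for $H_t^{\alpha-d}(x+1)$. Its first $s$ steps have $(\alpha-d)$-value at least $s\lambda(\alpha-d)-4te$ and $\alpha$-value at most $s\lambda(\alpha)+2te$. So
\[dX\le s\bigl(\lambda(\alpha)-\lambda(\alpha-d)\bigr)+6te.\]
Likewise the displacement $X'$ of an optimal path for $H_s^{\alpha+d}(x)$ satisfies $dX'\ge s(\lambda(\alpha+d)-\lambda(\alpha))-4te$. Since $s\Gamma(\alpha,d)\ge11te$, we get $X'>X$. The two paths therefore meet at a site $z$. Exchanging their initial parts shows that $G_{\site{0,x+1},z}-G_{\site{0,x},z}$ lies between the two sides of \eqref{jump}, in the stated order.

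Now let $t\le L^J$. Starting from $\beta$, raise the tilt through $J$ successive barriers by \eqref{jump}, stopping if $te<R$ at the current time and barrier. If we never stop, the time drops to $1$, where the oscillation is at most $K$. Either way $\nabla_t^\beta\le\nabla_s^{\beta'}$ w.o.p.\ for a deterministic $s$ and $\beta'\le\beta+D$ such that $H_s^{\beta'}(\cdot)$ oscillates by at most $4R$. Summing gives $H_t^\beta(x)-H_t^\beta(0)\le4R+Dx$ for $x\ge0$. The barriers on the left give the lower bound symmetrically.

Part (b). We have $\Gamma(\alpha,d)\le d$, while $\eta$ is at least a power of $L^{-1}$. So some $d=4^kL^3\delta$ with bounded $k$ satisfies $\Gamma(\alpha,4d)\le L\Gamma(\alpha,d)$. For $|\beta-\alpha|\le d$,
\[\Gamma(\beta,C_0\delta)\le C_0\delta\,\lambda''[\alpha-2d,\alpha+2d]\le\frac{C_0\delta}{2d}\Gamma(\alpha,4d)\le C_0L^{-2}\Gamma(\alpha,d).\]
Also $\eta\le L^{-2}\Gamma(\alpha,d)$. Thus $[\alpha-d,\alpha+d]$ is a barrier.
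\end{proof}

The next lemma starts the induction.

\begin{lemma}\label{lm:base}
If $K\ge L^{3+8/(p-2)}$, then $\sF_K(L^2,8LK)$ holds at all bounded tilts.
\end{lemma}

\begin{proof}
Let $K_*=L^{4/(p-2)}$. By \eqref{az} and Azuma's inequality, w.o.p.
\[|H_t^{K_*,\beta}-t\lambda_{K_*}(\beta)|\le LK_*\sqrt t\le LK+L^{-2}t.\]
By \eqref{animal} and \eqref{self}, w.o.p.\ $0\le H_t^{K,\beta}-H_t^{K_*,\beta}\le CL^{-2}t+LK$. With \eqref{trunc} we get $|H_t^{K,\beta}-t\lambda(\beta)|\le2LK+CL^{-2}t$. So every fixed interval on which $\lambda$ is not affine is a $(K,2LK)$-barrier. Every half-line contains infinitely many disjoint such intervals, and Lemma \ref{lm:bar}(a) applies.
\end{proof}

\subsection{A lower bound on $\Gamma$}
This lemma is needed only for Theorem \ref{th:all}.

\begin{lemma}\label{lm:tube}
Fix $a_0<\operatorname{ess\,sup}\w_0$. Let $w$ be dual to $\alpha$ with $\bar g(w)\le a_0$. Let $K\ge L$ and $\delta\le1\le R$. If $\sC_K(\delta,R,\eta)$ holds at $\alpha$ and $\alpha\pm\delta$, then $\Gamma(\alpha,L\delta)+\eta\ge\delta/(LR)^2$.
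\end{lemma}

\begin{proof}
Suppose not, and let $t=\lceil LR^3/\delta\rceil$. Up to time $t$ the errors in $\sC_K$ at these three tilts are at most $2R$, and $t\Gamma(\alpha,\delta)\le R$. Let $\gamma$ be optimal for $H_t^{K,\alpha}$. W.o.p.\ its first $s$ steps have $\alpha$-value at least $s\lambda(\alpha)-4R$. The upper bounds at $\alpha\pm\delta$ and \eqref{sub} then confine $\gamma$ to the tube $|\gamma_s-ws|\le7R/\delta$, $s\le t$. Hence its truncated weight is at most $t\bar g(w)+o(t)$. Fix $a_0<a_1<a_2<\operatorname{ess\,sup}\w_0$. Then $\gamma$ has at least $ct$ sites of weight at most $a_1$.

Select each such site of the whole tube independently with probability $\rho=\sqrt{\delta/(tR)}$, and resample its weight conditioned to exceed $a_2$. With probability tending to one this raises $H_t^{K,\alpha}$ by at least $c\rho t\ge c\sqrt L\,R$. The density of the new law with respect to the old has second moment at most $(1+C\rho^2)^{CtR/\delta}\le C$. By Cauchy--Schwarz, $|H_t^{K,\alpha}-t\lambda(\alpha)|\le2R$ holds w.o.p.\ under both laws. This is a contradiction.
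\end{proof}

\section{Induction over scales}\label{s:ind}

Let $\delta_i=L^{-i}$. We treat two cases together.

{\bf Case 1.} The direction $\xi$ is fixed and regular. Put $r=\max\{1,3/(p-2)\}$ and $m_i=m(\delta_i)$. Then $\theta=1/(2+r)$.

{\bf Case 2.} We have $p>4$, and $\xi\in\mathcal K$ as in Theorem \ref{th:all} may vary with $L$. Put $r=\max\{1,2/(p-4)\}$ and $m_i=\delta_i$. Then $\theta_0=1/(1+3r)$.

In Case 2, one $a_0$ works in Lemma \ref{lm:tube} for all tilts near those dual to $\mathcal K$. Otherwise, by compactness, some tilt is dual both to a point of $\mathcal K$ and to a $w$ with $\bar g(w)=\operatorname{ess\,sup}\w_0$. Then $\bar g$ reaches its maximum along a nonconstant affine piece and has a corner at $w$. This is excluded by \cite[Theorem 2.10]{GRS}, which gives differentiability on the closed percolation cone.

In both cases, by \eqref{reg} or trivially, for fixed $0\le j\le i$
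\begin{equation}\label{dens}
m_i/\delta_i\ge L^{-1}\max\{1,\,m_j/\delta_j\}.
\end{equation}
Fix $\e\in(0,1)$ and integers $I\ge b\ge14+10/\e$. Define
\begin{gather*}
\kappa_i=\e i+3b,\qquad A=C_p\kappa_I,\qquad K_i=L^A\delta_i^{-r},\\
R_i=L^{\kappa_i}K_im_i/\delta_i,\qquad\eta_i=R_iK_i^{1-p}/\delta_i.
\end{gather*}
Here $C_p$ is a large constant that depends only on $p$. Note that $R_i\ge K_i\ge L/\delta_i$. In Case 1, $\eta_i/(\delta_im_i)=L^{\kappa_i}K_i^{2-p}\delta_i^{-3}$. In Case 2, $\eta_iR_i^2/\delta_i=L^{3\kappa_i}K_i^{4-p}\delta_i^{-2}$. So the choice of $r$ gives, for $i\le I$,
\begin{equation}\label{eta}
\eta_i\le L^{-2}\delta_im_i\ \text{ in Case 1},\qquad\eta_i\le L^{-7}\delta_i/R_i^2\ \text{ in Case 2}.
\end{equation}

\begin{proposition}\label{pr:ind}
For $b\le i\le I$ the following hold.
\begin{enumerate}
\item[(a)] $\sF_{K_i}(\delta_i,R_i)$ holds within $L^{10}\delta_i$ of $\beta_*$.
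\item[(b)] For $K'\ge K_i$, $\ \sC_{K'}(\delta_i,L(R_i+K'),\eta_i)$ holds within $L^9\delta_i$ of $\beta_*$.
\item[(c)] In Case 2, $\Gamma(\alpha,L\delta_i)\ge L^{-5}\delta_i/R_i^2\ge L^2\eta_i$ for $|\alpha-\beta_*|\le L^8\delta_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) implies (b) by Proposition \ref{pr:big}. Part (b) with $K'=K_i$ implies (c) by Lemma \ref{lm:tube} and \eqref{eta}. We prove (a), assuming the proposition for smaller indices.

Call $j$ {\sl good} if $m_{j-1}\ge L^\e m_j$. Let $j$ be the largest good index in $[b,i-b]$, and put $R'=8L(R_{j+4}\vee K_i)$. If there is no such index, put $j=0$ and $R'=8LK_i$. The index $j$ depends on $L$ but has finitely many possible values, which we treat separately.

{\bf Step 1.} We show that $\sF_{K_i}(L^2\delta_j,R')$ holds within $\delta_j$ of $\beta_*$. For $j=0$ this is Lemma \ref{lm:base}. Otherwise use (b) at index $j+4$ with $K'=K_i$. By Lemma \ref{lm:bar} it suffices to find, on each side of $\beta_*$, a number tending to infinity of $\delta_j$-separated points $\alpha$ with
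\[2\delta_j\le|\alpha-\beta_*|\le\delta_{j-1}\qquad\text{and}\qquad\Gamma(\alpha,\delta_{j+1})\ge L^2\eta_{j+4}.\]
In Case 2 every $\alpha$ in this range qualifies, by (c).

In Case 1 consider the intervals $(3^k\delta_j,3^{k+1}\delta_j]$ with $k\ge1$ and $3^{k+1}\le L$. Let $l=\log^4L$. By \eqref{reg}, $V_+$ is at most $lm_j$ at the start of the first interval and grows by at most a factor $l$ across each. At the end of the last it is at least $m_{j-1}/l\ge L^\e m_j/l$. If it increases by $m_j$ or more across only $N$ of the intervals, then $L^\e/l\le l^N(l+\log L)$. Hence $N\to\infty$.

Translate one of these $N$ intervals by $\beta_*$ and cover it by at most $2L^2$ intervals of length $\delta_{j+1}$ with centers inside it. One of them has $\lambda''$-mass at least $m_j/(2L^2)$. By \eqref{eta} its center satisfies
\[\Gamma(\alpha,\delta_{j+1})\ge\delta_{j+3}m_j/4\ge L^2\eta_{j+4}.\]
Keeping every second center gives the separation. The left side is handled with $V_-$.

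{\bf Step 2.} Apply Lemma \ref{lm:del} with $D=L^2\delta_j$, $\delta=\delta_j/2$ and $\delta'=\delta_i$. It gives $\sF_{K_i}(\delta_i,L^3R'\delta_j/\delta_i)$ within $\delta_j/2\ge L^{10}\delta_i$ of $\beta_*$. It remains to check that
\begin{equation}\label{check}
L^3R'\delta_j\le L^{\kappa_i}K_im_i.
\end{equation}
If $j\ne0$, then \eqref{dens}, $r\ge1$ and $\kappa_i-\kappa_{j+4}\ge10$ give
\[R_{j+4}\delta_j=L^{4+\kappa_{j+4}}K_{j+4}m_{j+4}\le L^{\kappa_i-5}K_im_i.\]
No index in $(j,i]\cap[b,i-b]$ is good. The rest of $(j,i]$ splits into at most two runs of length at most $b$. So \eqref{dens} gives
\[\delta_j\le Lm_j\le L^{\e i+2b+3}m_i\le L^{\kappa_i-5}m_i.\]
The last two displays imply \eqref{check}.
\end{proof}

\section{Busemann functions}\label{s:up}

\begin{lemma}\label{lm:rate}
Let $R\ge1$ and let $\sC_K(\delta,R,\eta)$ hold within $L^3\delta\le1$ of $\beta_*$. Suppose $\phi:=\min_\pm\Phi(\pm L^2\delta)\ge L(\eta+R/n)$. Then $\E|\Delta(0,y)|\le L^4\delta$ whenever $|y-nv|\le n\phi/(5L^2\delta)$.
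\end{lemma}

\begin{proof}
As in Lemma \ref{lm:bar}(b), some $d=8^kL^2\delta$ with bounded $k$ has $\Phi(8d)\le L\Phi(d)$. For $d/2\le s\le2d$,
\[\Gamma(\beta_*+s,C_0\delta)\le C_0\delta\,\Phi'_+(4d)\le C_0\delta\,\Phi(8d)/(4d)\le C_0\Phi(d)/L.\]
So at these tilts the error in $\sC_K$ at time $n$ is $o(n\Phi(d))$.

Let $nv+X$ be the endpoint of an optimal path for $H_n^{K,\beta_*+d}$, and let $n\lambda(\beta_*)+F$ be its truncated $\beta_*$-value. W.o.p.
\[F+dX\ge(1-o(1))n\Phi(d),\qquad F+sX\le n\Phi(s)+o(n\Phi(d))\ \text{ for }s\in\{d/2,2d\}.\]
Since $\Phi(d/2)\le\Phi(d)/2$ and $\Phi(2d)\le L\Phi(d)$, it follows that
\begin{equation}\label{XF}
(1-o(1))n\Phi(d)\le dX\le Ln\Phi(d)\qquad\text{and}\qquad F\ge-Ln\Phi(d).
\end{equation}
Let $W=\lfloor n\Phi(d)/(2d)\rfloor$. By convexity $n\Phi(d)/d\ge n\phi/(L^2\delta)$, which tends to infinity. So w.o.p.\ $y+W\le nv+X$. The symmetric construction gives a path that ends to the left of $y$, so in particular $1\le y\le n-W$. Lemma \ref{lm:soft} and $G\ge G^K$ give
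\[\E\Delta(0,y)^+\le CLn\Phi(d)/W\le CL^3\delta.\]
The negative part is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ae}]
By Lemma \ref{lm:reg} we are in Case 1. Given $n$, define $L$ by $n=L^{4A}\delta_I^{-2-r}$. Proposition \ref{pr:ind}(b) supplies $\sC_{K_I}(\delta_I,2LR_I,\eta_I)$. By \eqref{reg},
\[\phi\ge(L^2-1)\delta_I\min_\pm V_\pm(\delta_I)\ge L\delta_Im_I.\]
Also $R_I/n=L^{\kappa_I-3A}\delta_Im_I$. With \eqref{eta} this verifies the hypothesis of Lemma \ref{lm:rate}. The range of $y$ it allows has radius at least $n\delta_I/(5L^2)$, which exceeds $2n^{1-\theta}=2nL^{-4A\theta}\delta_I$. By \eqref{ED}, in this range
\[\cE^\xi(\site{n+1,y})\le L^{4-I}=n^{-(I-4)/(4A+I/\theta)}.\]
The ratio $A/I=C_p(\e+3b/I)$ is as small as we wish if $\e$ is small and then $I$ is large. So the exponent approaches $-\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:all}]
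We are in Case 2. Define $L$ by $n=L^{4A}\delta_I^{-1-3r}$. By Proposition \ref{pr:ind}(c) and \eqref{eta},
\[\Phi(\pm L^2\delta_I)\ge\Gamma(\beta_*\pm L\delta_I,L\delta_I)\ge L^{-5}\delta_I/R_I^2\ge L(\eta_I+2LR_I/n).\]
Lemma \ref{lm:rate} gives (i) as in the previous proof. The bound is uniform because $\xi$ was allowed to vary with $L$.

Fix $s>2r$. With $A/I$ small and $I$ large, Proposition \ref{pr:ind}(c) also shows that $\Gamma(\beta,d)\ge cd^{1+s}$ for bounded $d$, uniformly over tilts dual to $\mathcal K$. Let $w\le w'$ be first coordinates of points of $\mathcal K$, dual to $\beta-d$ and $\beta+d$ respectively. Then $\Gamma(\beta,d)\le d(w'-w)$, so $d\le C(w'-w)^{1/s}$. Thus the dual tilt is unique and H\"older continuous of order $1/s$. Since $\nabla g=(\lambda(\beta_*)-\beta_*,\lambda(\beta_*))$, part (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fl}]
Keep the parameters from the proof of Theorem \ref{th:ae}, truncate at $K_I$, and let $y=\lfloor nv\rfloor$. Curvature gives $\Phi(s)\le Cs^2$ and $m_I\le C\delta_I$. So $K_I$, and the error in $\sC_{K_I}$ at $\beta_*$ and time $n$, are at most $Cn\delta_I^2$.

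By \eqref{XF}, w.o.p.\ a path from $\site{0,0}$ ends to the right of $\site{n,y}$ with $\beta_*$-value at least $n\lambda(\beta_*)-CL^5n\delta_I^2$. Reflect the lattice through a point and use the symmetric half of that construction. This gives a path to $\site{n,y}$ that starts to the right of $\site{0,0}$ and obeys the same bound. The two paths cross. After an exchange of tails, one joins $0$ to $u_n$ and the other has $\beta_*$-value at most $n\lambda(\beta_*)+Cn\delta_I^2$. Hence w.o.p.
\[G^{K_I}_{0,u_n}\ge n\lambda(\beta_*)-\beta_*y-L^6n\delta_I^2=\E B(0,u_n)-L^6n\delta_I^2.\]
The exponent of $n$ in $L^6n\delta_I^2$ is as close to $\chi$ as we wish. Since $\E G_{0,u_n}\le g(u_n)\le\E B(0,u_n)$, the theorem follows. We have also shown that for each $\e>0$ and large $n$,
\begin{equation}\label{def}
\E\bigl[B(0,u_n)-G^K_{0,u_n}\bigr]\le n^{\chi+\e}\qquad\text{for all }K\ge n^{\chi+\e}.
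\end{equation}
\end{proof}

\section{Lower bounds}\label{s:low}

We prove Theorem \ref{th:low}. Let $y=\lfloor(n+1)v\rfloor$ and $\cE=\cE^\xi(u_{n+1})=\E|\Delta(0,y)|$. The first paragraph of the proof of Lemma \ref{lm:soft} shows that
\begin{equation}\label{dp}
B(\site{0,x},\site{t,0})=\max_z\{G_{\site{0,x},\site{t,z}}+B(\site{t,z},\site{t,0})\}.
\end{equation}
In both parts we alter the right side without touching the weights before time $n$.

\subsection{Exponential weights}
Here $B$ is the explicit stationary model \cite[Section 8]{GRS}. Its increments along an antidiagonal are i.i.d.\ and nondegenerate with finite variance, and $\operatorname{Var}B(0,\site{n,y})\le Cn^{2/3}$ \cite{BCS}.

Replace the increments at time $n$ by an independent copy, and define $\tilde B$ through \eqref{dp} with $t=n$. Consider $B-\tilde B$ around the parallelogram with corners $\site{0,0}$, $\site{0,W}$, $\site{n,y+W}$, $\site{n,y}$. Its $L^1$ norm is at most $2W\cE$ along the side at time $0$ and at least $c\sqrt W$ along the side at time $n$. Along the other two sides it is at most $Cn^{1/3}$. By additivity $2W\cE\ge c\sqrt W-2Cn^{1/3}$. Take $W$ to be a large multiple of $n^{2/3}$.

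\subsection{Power tails}
Assumption \eqref{ass} holds for each $p\in(2,\alpha)$. Letting $p\uparrow\alpha$ gives the upper bound, and gives \eqref{def} with $\chi=3/(2\alpha-1)$.

Let $K=n^{\chi+2\e}$ and $W=\lceil K^\alpha/n\rceil$. Choose integers $s\in[n,2n)$ and $X\in[1,W]$ uniformly and independently of everything else. Resample the weight at $z=\site{s,X+\lfloor sv\rfloor}$ conditioned to exceed $8K$. Let $h(x)$ be \eqref{dp} with $t=2n$, and let $h^K(x)$ be the same with $G^K$ in place of $G$. A tilde marks quantities computed from the new weights, with $B$ at time $2n$ unchanged.

The new law has density $N/\E N$, where $N$ counts the weights above $8K$ among the $nW$ candidate sites. Since $\E N\ge c$, this density is bounded in $L^2$. So events of vanishing probability keep that property under the new law.

With probability tending to one, $\w_z\le K$, and $B(\site{0,X},z)-G_{\site{0,X},z}\le K$ by \eqref{def}. Going through $z$ then gives $\tilde h(X)\ge h(X)+6K$. By \eqref{def} also $\E[h(0)-h^K(0)]=o(K)$. Transferring this to the new law, with probability tending to one
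\[\tilde h(0)\le\tilde h^K(0)+K\le h(0)+2K.\]
Thus $\tilde h-h$ varies by at least $4K$ on $[0,W]$.

Put $\Sigma=\sum_{x=0}^{W-1}|\Delta(x,y+x)|$. Passage times up to time $n$ are unchanged, so $\Sigma+\tilde\Sigma\ge4K$ with probability tending to one. By Cauchy--Schwarz $\P(\tilde\Sigma\ge2K)\le C\,\P(\Sigma\ge2K)^{1/2}$. Hence $\P(\Sigma\ge2K)\ge c$, and
\[\cE=\E\Sigma/W\ge cnK^{1-\alpha}=c\,n^{-\frac{\alpha-2}{2\alpha-1}-2(\alpha-1)\e}.\]
As $\e$ is arbitrary, Theorem \ref{th:low} is proved. \qed

\appendix
\section{Auxiliary inequalities}\label{app}

{\sl Disjoint occurrence} \cite{BK,AGH}. Let $\cA$ and $\cB$ be increasing events determined by finitely many independent real variables. Let $\cA\circ\cB$ be the event that the values on two disjoint sets of coordinates force $\cA$ and $\cB$ respectively. Then
\begin{equation}\label{BK}
\P(\cA\circ\cB)\le\P(\cA)\P(\cB).
\end{equation}

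{\sl Lattice animals} \cite[Theorem 2.3]{Mar}. Let $\{Z_x\}_{x\in\Z^2}$ be i.i.d.\ and nonnegative. Let $N_k$ be the largest sum over a connected set of $k$ sites that contains the origin. With an absolute constant $C$,
\begin{equation}\label{animal}
\E N_k\le Ck\int_0^\infty\P(Z_0>x)^{1/2}\,dx.
\end{equation}
For $p>2$ the integral is at most a constant multiple of $\|Z_0\|_p$. The bound also holds for independent variables stochastically dominated by $Z_0$. Taking $Z_x=(\w_x-K)^+$ gives
\begin{equation}\label{trunc}
0\le\lambda-\lambda_K\le CK^{1-p/2}.
\end{equation}

{\sl Self-bounding functions} \cite[Theorem 6.12]{BLM}. Let $M$ be the maximum, over a finite family of index sets, of sums of independent variables with values in $[0,K]$. Then $M/K$ is self-bounding, and so
\begin{equation}\label{self}
\P(M\ge2\E M+LK)\le e^{-3L/8}.
\end{equation}

{\sl Bounded differences.} Changing all weights at one time changes $H_t^{K,\beta}$ by at most $K$. By Azuma's inequality, $H_t^{K,\beta}$ deviates from its mean by more than $xK\sqrt t$ with probability at most $2e^{-x^2/2}$. The means are superadditive in $t$. Taking the maximum over the $t+1$ possible midpoints gives $\E H^{K,\beta}_{2t}\le2\E H^{K,\beta}_t+CK\sqrt{t\log2t}$. Summing over dyadic multiples of $t$,
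\begin{equation}\label{az}
0\le t\lambda_K(\beta)-\E H_t^{K,\beta}\le CK\sqrt{t\log2t}.
\end{equation}

\begin{thebibliography}{99}
\bibitem{AGH} R.~Arratia, S.~Garibaldi, and A.~W. Hales. The van den Berg--Kesten--Reimer operator and inequality for infinite spaces. {\em Bernoulli} 24, 2018.
\bibitem{BBS} M.~Bal\'azs, O.~Busani, and T.~Sepp\"al\"ainen. Local stationarity of exponential last passage percolation. arXiv:2001.03961.
\bibitem{BCS} M.~Bal\'azs, E.~Cator, and T.~Sepp\"al\"ainen. Cube root fluctuations for the corner growth model associated to the exclusion process. {\em Electron. J. Probab.} 11, 2006.
\bibitem{BK} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. {\em J. Appl. Probab.} 22, 1985.
\bibitem{BBP} G.~Biroli, J.-P. Bouchaud, and M.~Potters. Extreme value problems in random matrix theory and other disordered systems. {\em J. Stat. Mech.} P07019, 2007.
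\bibitem{BLM} S.~Boucheron, G.~Lugosi, and P.~Massart. {\em Concentration Inequalities}. Oxford University Press, 2013.
\bibitem{BF} O.~Busani and P.~L. Ferrari. Universality of the geodesic tree in last passage percolation. arXiv:2008.07844.
\bibitem{EJS} E.~Emrah, C.~Janjigian, and T.~Sepp\"al\"ainen. Optimal-order exit point bounds in exponential last-passage percolation via the coupling technique. arXiv:2105.09402.
\bibitem{FP} P.~A. Ferrari and L.~P.~R. Pimentel. Competition interfaces and second class particles. {\em Ann. Probab.} 33, 2005.
\bibitem{GRS} N.~Georgiou, F.~Rassoul-Agha, and T.~Sepp\"al\"ainen. Stationary cocycles for the corner growth model. arXiv:1404.7786, version 4.
\bibitem{HM} B.~Hambly and J.~B. Martin. Heavy tails in last-passage percolation. {\em Probab. Theory Related Fields} 137, 2007.
\bibitem{JRS1} C.~Janjigian, F.~Rassoul-Agha, and T.~Sepp\"al\"ainen. Strong existence and uniqueness of the tilt-indexed Busemann process in the planar corner growth model. arXiv:2507.08757.
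\bibitem{JRS2} C.~Janjigian, F.~Rassoul-Agha, and T.~Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.
\bibitem{Mar} J.~B. Martin. Linear growth for greedy lattice animals. {\em Stochastic Process. Appl.} 98, 2002.
\bibitem{NP} C.~M. Newman and M.~S.~T. Piza. Divergence of shape fluctuations in two dimensions. {\em Ann. Probab.} 23, 1995.
\bibitem{OAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math, 2026.
\bibitem{Qia} R.~Qian. Local jumps of Busemann functions in uniform last-passage percolation. arXiv:2612.38671.
\bibitem{Zha} Y.-C. Zhang. Non-universal roughening of kinetic self-affine interfaces. {\em J. Physique} 51, 1990.
\end{thebibliography}
\end{document}
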